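\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fri}{\mathfrak i}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kil}{Kil}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
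\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Affine vertex algebras via inverse reduction]
{Affine vertex algebras of arbitrary Lie algebras via inverse reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adamovi\'c and Babichenko realized the Nappi--Witten vertex operator algebra by inverting a quantum Hamiltonian reduction, and proposed to treat other non-reductive Lie algebras in a similar way. We develop such a method for the affine vertex algebra $V^\kappa(\g)$ of every finite-dimensional complex Lie algebra $\g$, at every level $\kappa$. We prove that $V^\kappa(\g)$ embeds in a completed tensor product of a differential field, a $\beta\gamma$ system and the affine vertex algebra of a reductive Lie algebra, with $\dim\g$ independent fields in total. We then determine the centre of $V^\kappa(\g)$ birationally. The field of rational central elements is isomorphic to the field of classical gauge invariants at the level $\kappa+\frac12\Kil$, where $\Kil$ is the Killing form. This is a birational analogue of the theorems of Duflo and Feigin--Frenkel which holds for all affine vertex algebras.
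\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physics background}
Wess--Zumino--Witten models on non-reductive groups give exact string backgrounds, the first of which was the plane wave of Nappi and Witten \cite{NW}. Their currents tend to behave like free fields. The Nappi--Witten currents can be written with four free bosons \cite{KK}, and the non-semisimple part of any such model has integral central charge \cite{FS}. One therefore expects that every current algebra is built from reductive currents and free fields, and that its radical causes no quantum corrections beyond one loop. We shall prove precise forms of both statements.

\subsection{Non-reductive affine vertex algebras: state of the art}
Throughout, $\g$ is a finite-dimensional complex Lie algebra and $\Kil$ is its Killing form. A \emph{level} is any invariant symmetric bilinear form $\kappa$ on $\g$, possibly degenerate. The vertex algebra $V^\kappa(\g)$ is freely generated by $\g$, with
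$$[x_\lambda y]=[x,y]+\lambda\kappa(x,y).$$

For reductive $\g$, free field realizations and the centre of $V^\kappa(\g)$ are known from the work of Feigin and Frenkel (cf.\ \cite{FF,Fr}). For non-reductive $\g$, the published results known to us concern particular families. The Nappi--Witten algebra $\fh_4$ was studied in \cite{BJP,BKRS}. The centre at the critical level was found by Arakawa and Premet \cite{AP} for a class of centralizers of nilpotent elements, and Molev \cite{M1,M2} constructed Segal--Sugawara vectors for centralizers in type $A$ and for Takiff algebras.

Inverse quantum Hamiltonian reduction was developed for $\mathfrak{sl}_2$ in \cite{A}, and has been extended to type $A$ (cf.\ \cite{Fe,BN}). Adamovi\'c and Babichenko \cite{AB} applied it to $\fh_4$. They make one commutative current invertible, split off a half-lattice algebra $\Pi$, and are left with the Heisenberg--Virasoro algebra. Their last open problem is to extend this approach to more general non-reductive algebras.

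\subsection{Inverse reduction}
Let $\W_n$ be the Weyl vertex algebra with generators $\beta_j,\gamma_j$ $(1\le j\le n)$ and $[{\beta_i}_\lambda\gamma_j]=\delta_{ij}$. The symbol $\hot$ means that formal power series in the $\gamma_j$ are allowed (cf.\ Subsection \ref{ss-base}). We regard a differential field as a commutative vertex algebra.

\begin{theorem}\label{thmA}
For every $\g$ and $\kappa$ there are a differential field $K\supset\C$ of differential transcendence degree $\delta$, a reductive Lie algebra $\fr$ with a level $\kappa'$, and an embedding
$$V^\kappa(\g)\hookrightarrow \big(K\otimes V^{\kappa'}(\fr)\big)\hot\W_n,\qquad \dim\g=\delta+\dim\fr+2n.$$
If $\kappa$ is nondegenerate, one can take $K=\C$, and the image is the joint kernel of $n$ derivations.
\end{theorem}

\begin{itemize}
\item After composing with the Wakimoto realization of $V^{\kappa'}(\fr)$, every affine vertex algebra has a faithful free field realization with exactly $\dim\g$ independent fields.
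\item As a by-product we determine when $V^\kappa(\g)$ is simple (Corollary \ref{simple}).
\end{itemize}

\subsection{The centre at an arbitrary level}
Set $B=\kappa+\frac12\Kil$. Let $V_\hbar$ be the vertex algebra over $\C[\hbar]$ freely generated by $\g$, with $[a_\lambda b]=\hbar\{a_\lambda b\}$ and
\begin{equation}\label{family}
\{x_\lambda y\}=[x,y]+\lambda B(x,y)-\tfrac{\hbar}{2}\lambda\Kil(x,y)\qquad(x,y\in\g).
\end{equation}
At $\hbar=1$ this is $V^\kappa(\g)$. At $\hbar=0$ it is the classical affine Poisson vertex algebra $\cP^B(\g)$. The latter consists of the polynomial functions on $\g^*[[t]]$, and $X\in\g[t]$ acts on it through the gauge transformation $\alpha\mapsto\alpha\circ\ad X+B(X',\cdot)$.

A vector $v$ in any of these algebras is a \emph{semi-invariant} of weight $\chi\in\g^*$ if $\{x_\lambda v\}=\chi(x)v$ for all $x\in\g$. The centre consists of the semi-invariants of weight $0$.

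\begin{theorem}\label{thmB}
Let $\g$ and $\kappa$ be arbitrary.
\begin{enumerate}
\item The semi-invariants of $V^\kappa(\g)$ generate a commutative vertex algebra without zero divisors. The ratios of semi-invariants of equal weight form a differential field $\cZ^\kappa(\g)$.
\item There is an isomorphism of differential fields
$$\big(\Frac\cP^B(\g)\big)^{\g[t]}\ \cong\ \cZ^\kappa(\g).$$
\item For each $f$ on the left there are semi-invariants $a,a'\in V_\hbar$ of equal weight such that $a'/a$ specializes to $f$ at $\hbar=0$, and to the image of $f$ at $\hbar=1$.
\end{enumerate}
\end{theorem}

If the radical of $\g$ is nilpotent, for instance if $\g$ is perfect or nilpotent, then only the weight $\chi=0$ occurs. In that case $\cZ^\kappa(\g)$ is the fraction field of the centre. The theorem also shows that $\cZ^\kappa(\g)$ depends only on $B$ up to a non-zero factor. In contrast with the semisimple case, a perfect Lie algebra can have a non-trivial centre at every level (Example \ref{ex-sl2}).

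\subsection{Methods}
Both proofs are inductions over abelian and Heisenberg ideals. For enveloping algebras this scheme is classical (cf.\ \cite{Di}), and Sadetov \cite{Sa} used it for symmetric algebras over a growing ground field. Here the ground field is a differential field, and the central term changes at each step. The main point is Proposition \ref{abelian}. It shows that the quantum correction created by one step is a single trace, which is exactly the one needed to preserve the shift by half the Killing form. We use the Feigin--Frenkel theorem for semisimple Lie algebras as an input. Duflo's theorem \cite{Du} is the model for Theorem \ref{thmB}, but is not used.

\section{Preliminaries}

\subsection{Vertex algebras}
We follow \cite{Kac}. We write $ab=a_{(-1)}b$ and denote the translation operator by $\partial$. Two elements \emph{commute} if their $\lambda$-bracket is zero. We use the commutator formula and
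\begin{gather}
[a_\lambda bc]=[a_\lambda b]c+b[a_\lambda c]+\int_0^\lambda[[a_\lambda b]_\nu c]\,d\nu,\label{W1}\\
(ab)_{(n)}=\sum_{k\ge0}\big(a_{(-1-k)}b_{(n+k)}+b_{(n-1-k)}a_{(k)}\big).\label{W2}
\end{gather}
In particular, if $f$ commutes with $c$, then
\begin{equation}\label{W3}
[(fb)_\lambda c]=\sum_{k\ge0}\frac1{k!}(\partial^kf)\,\frac{d^k}{d\lambda^k}[b_\lambda c].
\end{equation}
A \emph{conformal derivation} of $\V$ is a linear map $D_\lambda:\V\to\V[\lambda]$ such that $D_\lambda\partial=(\lambda+\partial)D_\lambda$, and such that \eqref{W1} and the Jacobi identity hold with $D_\lambda$ in place of $[a_\lambda\,\cdot\,]$. It \emph{preserves} a subspace $U$ if $D_\lambda U\subset U[\lambda]$.

We write $K\{u\}$ for the algebra of differential polynomials over $K$ in a finite set of variables $u$, and $K\langle u\rangle$ for its fraction field.

\subsection{Current algebras over a differential ring}\label{ss-current}

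\begin{definition}
Let $K$ be a commutative differential $\C$-algebra. A \emph{current algebra of rank $m$ over $K$} is a vertex algebra $\V$ with a central subalgebra $K$ and elements $y_1,\dots,y_m$ such that:
\begin{itemize}
\item the ordered monomials in the modes $y_{a(-k)}$, $k\ge1$, applied to the vacuum form a $K$-basis of $\V$;
\item for $y,y'$ in $\fk=K\oplus\bigoplus_aKy_a$ we have $[y_\lambda y']=[y,y']+\lambda(y,y')$, with $[y,y']\in\fk$ and $(y,y')\in K$.
\end{itemize}
\end{definition}

The number of factors in a monomial defines the PBW filtration, and $\gr\V=K\{y_1,\dots,y_m\}$. The form $(\cdot,\cdot)$ is symmetric and $K$-bilinear. The bracket is $K$-linear in its second argument, and
\begin{equation}\label{courant}
[fy,y']=f[y,y']+\partial f\cdot(y,y'),\qquad [y,y']+[y',y]=\partial(y,y').
\end{equation}
So $\fk/K$ is a Lie algebra over $K$ with an invariant form. The kernel $\fri\subset\fk$ of the form is itself a Lie algebra over $K$, in which $1$ is central.

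Let $D_\lambda$ be a conformal derivation preserving $K$ and $\fk$, for example $[y_\lambda\,\cdot\,]$ with $y\in\fk$. The Jacobi identity gives $D_\lambda(y,y')=(D_\lambda y,y')+(y,D_\lambda y')$. Hence $D_\lambda$ preserves $\fri$, and each of its coefficients is a \emph{semilinear derivation} of $\fri$. By this we mean a derivation $D$ of the bracket such that $D(fy)=\xi(f)y+fDy$ for some derivation $\xi$ of $K$. These remarks apply equally to Poisson vertex algebras.

\begin{lemma}\label{trich}
Let $\fri$ be a finite-dimensional Lie algebra over a field $K$ of characteristic zero, with a central element $1\ne0$. One of the following holds.
\begin{enumerate}
\item[(a)] There is an abelian ideal $\fa\supsetneq K1$.
\item[(b)] There is a non-abelian Heisenberg ideal $\fn$ with centre $K1$.
\item[(c)] $\fri=K1\oplus\fs$, where $\fs=[\fri,\fri]$ is semisimple or zero.
\end{enumerate}
In each case the ideal $\fa$, $\fn$ or $\fs$ can be chosen stable under all semilinear derivations.
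\end{lemma}

\begin{proof}
Let $\fn$ be the largest nilpotent ideal. If $D$ is a semilinear derivation, then $e^{\epsilon D}$ is a semilinear automorphism of $\fri((\epsilon))$. It preserves the largest nilpotent ideal, which is $\fn((\epsilon))$. So $D$ preserves $\fn$, its centre and its lower central series.

If the centre of $\fn$ is larger than $K1$, we are in case (a). Otherwise let $\fn=C^1\supset\dots\supset C^l=K1$ be the non-zero terms of the lower central series. If $l\ge3$, then $C^{l-1}$ is abelian and we are in case (a). If $l=2$, we are in case (b). If $l=1$, then the derived algebra of the radical lies in $K1$. The radical is then nilpotent, so it equals $K1$, and (c) follows from Levi's theorem.
\end{proof}

\subsection{Change of base}\label{ss-base}
Let $\V$ be a current algebra over $K$. Suppose that $u^1=y_1,\dots,u^d=y_d$ generate a commutative subalgebra $A=K\{u\}$, and that $\fa=K+\sum_pKu^p$ is preserved by $\fk$. Let $\widehat A\supset A$ be a commutative differential algebra. Assume that the action of $\fk$ on $A$ extends to an action on $\widehat A$ by conformal derivations, with $\fa$ acting as zero. An action is required to satisfy the Jacobi identity, and \eqref{W3} for $f\in K$.

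\begin{lemma}\label{base}
There is a vertex algebra $\widehat\V$ generated by subalgebras $\V$ and $\widehat A$ meeting in $A$, in which $\fk$ acts on $\widehat A$ in the given way. For the filtration by the number of factors $y_a$ with $a>d$, we have
$$\gr\widehat\V=\widehat A\{y_{d+1},\dots,y_m\}.$$
Conformal derivations of $\V$ and $\widehat A$ which agree on $A$, preserve $K$, $\fa$ and $\fk$, and are compatible with the action, extend to $\widehat\V$.
\end{lemma}

\begin{proof}
We follow the construction of chiral differential operators on a group \cite{AG}. The modes of $\fk$, with sums infinite in the positive direction allowed, form a Lie algebra over $K$. Its non-negative modes act on $\widehat A$ by derivations. Let $S$ be the induced module, on which $1_{(-1)}$ is the identity. By the PBW theorem, $S$ is a direct sum of copies of $\widehat A$ indexed by the ordered monomials in the $y_{a(-k)}$.

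The space $S$ is also an induced module for the semidirect product with the modes of $\widehat A$. Explicitly, for $f\in\widehat A$ the field $f(z)$ acts on $\widehat A$ as multiplication by $e^{z\partial}f$, and
$$[y_{(n)},f(z)]=\sum_{k\ge0}\binom nk z^{n-k}(y_{(k)}f)(z).$$
Induction on the length of a monomial gives $(fg)(z)=f(z)g(z)$. The fields $y(z)$ and $f(z)$ are local and translation covariant, so $S$ is a vertex algebra by the existence theorem \cite[Theorem 4.5]{Kac}.

There are two copies of $u^p$ in $S$, one in $\fk$ and one in $\widehat A$. Let $\bar u^p$ be their difference. Then $\widehat A\{\bar u\}$ is a commutative subalgebra, and $S$ is the direct sum of its images under the ordered monomials in the $y_{a(-k)}$, $a>d$. Since $[y_\lambda\bar u^p]\in\sum_qK[\lambda]\bar u^q$, the differential ideal of $\widehat A\{\bar u\}$ generated by the $\bar u^p$ is preserved by $\fk$. Its images under these monomials therefore span an ideal of $S$. The quotient is $\widehat\V$.

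Finally, the modes of a conformal derivation as in the statement act compatibly on all the data of the induction, and preserve this ideal.
\end{proof}

For $d=0$ and the trivial action, the lemma gives extension of scalars. For a differential field $K$, set
$$\widehat A_n(K)=K[[\gamma_1,\dots,\gamma_n]]\,[\partial^k\gamma_j\mid k\ge1].$$
If $\V$ is a current algebra over $K$, then so is $\V\otimes\W_n$. We denote its change of base along $K\{\gamma\}\subset\widehat A_n(K)$ by $\V\hot\W_n$ (cf.\ \cite{MSV}). This is a vertex algebra in the usual sense. An embedding $\V\hookrightarrow\V'\hot\W_{n'}$ over a field extension $K\subset K'$ induces, coefficientwise, an embedding $\V\hot\W_n\hookrightarrow\V'\hot\W_{n+n'}$.

\section{Splitting off Weyl vertex algebras}

In this section $\V$ is a current algebra of rank $m$ over a field $K$. The first proof adapts the method of Euler-like vector fields from \cite{BLM}.

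\begin{lemma}\label{split}
In Lemma \ref{base}, let $\widehat A=\widehat A_n(K')$ for a differential field $K'\supset K$, and put $\cO=K'[[\gamma]]$. Suppose that $u^p\in\cO+\sum_j\cO\,\partial\gamma_j$ for all $p$. Suppose also that $\fk$ acts on $\cO$ by $K'$-linear vector fields, independent of $\lambda$, which span the tangent space at $0$. Then $\widehat\V\cong\V'\hot\W_n$, where $\V'$ is a current algebra of rank $m-d-n$ over $K'$.
\end{lemma}

\begin{proof}
Let $\cE=\cO+\sum_j\cO\,\partial\gamma_j+\sum_{a>d}\cO y_a$. By \eqref{W1} and \eqref{W2}, $[\cE_\lambda\cE]\subset\cE+\cO\lambda$. An invertible matrix over $\cO$ transforms the $y_a$, $a>d$, into elements $b_1,\dots,b_n$ and $z_1,\dots,z_{m-d-n}$ with
$$[{b_i}_\lambda\gamma_j]=\delta_{ij},\qquad[{z_a}_\lambda\gamma_j]=0.$$
Every element of $\cE$ is uniquely a combination of $1,\partial\gamma_j,z_a,b_j$ with coefficients in $\cO$. Give $\gamma_j$ and $\partial\gamma_j$ degree $1$, give $b_j$ degree $-1$, and give $K'$ and $z_a$ degree $0$. Let $F^k\subset\cE$ consist of the elements all of whose terms have degree at least $k$.

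By the Jacobi identity, the brackets among the $b_j$ and $z_a$ commute with all $\gamma_i$. So they lie in $F^0[\lambda]$. It follows from \eqref{W1} and \eqref{W2} that $[{F^k}_\lambda F^l]\subset F^{k+l}[\lambda]$. Moreover, modulo $F^{k+l+1}$ this bracket may be computed as if the $b_j$ commuted with each other and with the $z_a$.

Hence the $K'$-linear derivation $D=(\sum_j\gamma_jb_j)_{(0)}$ acts on $F^k/F^{k+1}$ as the scalar $k$. Since $\cE$ is complete, each class in $F^k/F^{k+1}$ has a unique representative with eigenvalue $k$, and every vector with eigenvalue $k$ arises in this way. Let $\beta_j$ and $y'_a$ be the representatives of $b_j$ and $z_a$. Note that $D\gamma_j=\gamma_j$.

A bracket of eigenvectors is an eigenvector, so it is determined by its leading term. Thus $\beta_j,\gamma_j$ satisfy the relations of $\W_n$ and commute with the $y'_a$. The coefficients of $[{y'_a}_\lambda y'_b]$ have eigenvalue $0$ and commute with the $\gamma_j$. So this bracket lies in $K'+\sum_cK'y'_c+K'\lambda$. Finally, the symbols of the $\beta_j,y'_a$ form an $\cO$-basis of $\sum_{a>d}\cO y_a$. The description of $\gr\widehat\V$ now gives the claim.
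\end{proof}

The second lemma is a form of the decoupling of free fields \cite{GS}.

\begin{lemma}\label{heis}
Let $\fn\subset\fri$ be a Heisenberg subalgebra of dimension $2n+1$, with centre $K$, which is preserved by $\fk$. Then $\V\cong\V'\otimes\W_n$, where $\V'$ is a current algebra of rank $m-2n$ over $K$.
\end{lemma}

\begin{proof}
Choose a basis $1,w_1,\dots,w_{2n}$ of $\fn$ such that $[w_i,w_j]=\omega_{ij}$ is the standard symplectic matrix. The $w_i$ generate $\W_n$. Each $y\in\fk$ acts on $\fn$ by a $K$-linear derivation which kills $K$. So there is a unique element
\begin{equation}\label{Hy}
H_y=\tfrac12\sum h^{ij}(w_iw_j)+\sum l^iw_i,\qquad h^{ij}=h^{ji},\ l^i\in K,
\end{equation}
such that $y'=y-H_y$ commutes with all $w_i$. The map $y\mapsto y'$ is $K$-linear with kernel $\sum Kw_i$. Let $\fk'$ be its image.

By \eqref{W1}, $[{y_1'}_\lambda y_2']=[{y_1}_\lambda y_2']$ is the sum of an element of $\fk+K\lambda$ and a polynomial of degree at most two in the $w_i$. It commutes with the $w_i$, so it lies in $\fk'+K\lambda$. Filtering by the number of factors outside $\fn$ shows that the $w_i$ and a basis of $\fk'/K$ generate $\V$ freely.
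\end{proof}

\section{Realization at nondegenerate levels}

Let $\kappa$ be nondegenerate and let $\fa\subset\g$ be an isotropic ideal of dimension $n$. Then $\fa^\perp$ is an ideal, and $[\fa,\fa^\perp]=0$ by invariance. Put
$$\fr=\fa^\perp/\fa,\qquad\fh=\g/\fa^\perp\cong\fa^*.$$

\begin{proposition}\label{nondeg}
The Lie algebra $\fh$ acts by derivations on $V^\kappa(\fr)\hot\W_n$, and
$$V^\kappa(\g)\cong\big(V^\kappa(\fr)\hot\W_n\big)^{\fh}.$$
If $\fa$ is a maximal isotropic ideal, then $\fr$ is reductive.
\end{proposition}

\begin{proof}
Let $\gamma_1,\dots,\gamma_n$ be coordinates on the formal group of $\fh$. Let $\g$ act on $\widehat A=\widehat A_n(\C)$ through left invariant vector fields. The Maurer--Cartan form $\theta=g^{-1}\partial g\in\fh\otimes\widehat A$ satisfies $[y_\lambda\theta]=[\theta,y]+\lambda y$. Hence $u\mapsto\kappa(u,\theta)$, $u\in\fa$, defines an equivariant homomorphism from $A=\C\{\fa\}$ to $\widehat A$. The components of $\theta$ form a basis of $\sum_j\C[[\gamma]]\partial\gamma_j$. So this map is injective, and $\widehat A=\C[[\gamma]]\otimes A$.

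Apply Lemmas \ref{base} and \ref{split}. In the proof of the latter we may take $z_a\in\fa^\perp$, and we have $\fa\subset F^1$. Comparing leading terms gives $\V'=V^\kappa(\fr)$.

The right invariant vector fields act on $\widehat A$, commute with $\g$ and $\partial$, and have $A$ as their algebra of invariants. They extend to derivations of $\widehat\V$ which vanish on $V^\kappa(\g)$. The description of $\gr\widehat\V$ shows that there are no other invariants.

If $\fa$ is maximal, then every $\g$-stable ideal $\mathfrak j\subset\fr$ satisfies $\mathfrak j\cap\mathfrak j^\perp=0$, so it is a direct factor. This applies to the radical of $\fr$ and to the derived algebra of the radical. The latter is then perfect and solvable, hence zero. So $\fr$ is reductive.
\end{proof}

\begin{example}
Let $\fh_4$ have the brackets $[E,F]=I$, $[J,E]=E$, $[J,F]=-F$, and let the non-zero products be $\kappa(E,F)=\kappa(I,J)=1$. For $\fa=\C I$ we get
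$$E=e^{\gamma}b^+,\qquad F=e^{-\gamma}b^-,\qquad I=\partial\gamma,\qquad J=\beta,$$
where $[{b^+}_\lambda b^-]=\lambda$. This is the realization of \cite{KK}. The fields $e^{\pm\gamma}$ and $\beta$ generate $\Pi$. The factor $V^\kappa(\fr)$ is a rank two Heisenberg algebra, whereas \cite{AB} has the Heisenberg--Virasoro algebra in this position.
\end{example}

\begin{corollary}\label{simple}
For arbitrary $\g$ and $\kappa$, the vertex algebra $V^\kappa(\g)$ is simple if and only if $\kappa$ is nondegenerate and $V^\kappa(\fs)$ is simple for every simple ideal $\fs\subset\g$.
\end{corollary}

The levels at which $V^\kappa(\fs)$ is simple were determined in \cite{GK}.

\begin{proof}
The kernel of $\kappa$ generates a proper ideal, and simple ideals of $\g$ give tensor factors. So assume that $\kappa$ is nondegenerate and that $\g$ has no simple ideals. Take $\fa$ maximal. The preimage of $[\fr,\fr]$ in $\fa^\perp$ is a central extension of a semisimple algebra. Its derived algebra is a semisimple ideal of $\g$, hence zero. Thus $\fr$ is abelian.

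Every non-zero ideal of $V^\kappa(\g)$ contains a vector $v\ne0$ killed by $t\g[t]$. Suppose that $v$ involves generators outside $\fa^\perp$. Take its part of highest degree in these generators, and let $k$ be maximal such that a mode $y_{(-k)}$, $y\notin\fa^\perp$, occurs there. For $u\in\fa$, the operator $u_{(k)}$ acts on this part, to leading order, as $k\sum_y\kappa(u,y)\,\partial/\partial y_{(-k)}$. This contradicts $u_{(k)}v=0$ for a suitable $u$. So $v\in V^\kappa(\fa^\perp)$. The same argument with $u\in\fa^\perp$ gives $v\in V^\kappa(\fa)$, and with $u\in\g$ it gives $v\in\C\mathbf 1$.
\end{proof}

\section{Realization at arbitrary levels}

\begin{proof}[Proof of Theorem \ref{thmA}]
The nondegenerate case is Proposition \ref{nondeg}. For the general case, let $\V$ be a current algebra of rank $m$ over a differential field $K$ with field of constants $\C$. We construct an embedding of the required form by induction on $m$. At each step the sum of the rank, the differential transcendence degree and the number of Weyl generators stays the same. We apply Lemma \ref{trich} to the kernel $\fri$ of the form.

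\emph{Case (a).} Let $1,u^1,\dots,u^d$ be a basis of $\fa$. The Lie algebra $\fk/\fa$ acts on the affine space with coordinates $u^p$ by vector fields $\xi_y$. Let $n$ be the maximal dimension of their span at a point. Choose a $K$-point where this is attained, and $x_1,\dots,x_n\in\fk$ whose vector fields are independent there. Choose an affine subspace $\Sigma$ of codimension $n$ through this point and transversal to these fields, with coordinates $s_1,\dots,s_{d-n}$. Consider the homomorphism
$$\iota:K[u]\to K(s)[[\gamma]],\qquad \iota(f)=\Big(e^{\sum_j\gamma_j\xi_{x_j}}f\Big)\Big|_\Sigma .$$
Its Jacobian with respect to $(s,\gamma)$ is invertible, so the $\xi_y$ extend to $K(s)[[\gamma]]$. By the formula for the derivative of an exponential, the fields $\partial/\partial\gamma_j$ are linear combinations of the $\xi_y$. Both families have rank $n$, so they span the same module. In particular the $\xi_y$ kill $s$.

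Put $K'=K\langle s\rangle$, and let $y\in\fk$ act on $\widehat A_n(K')$ by
$$\sum_{j,k}\big((\lambda+\partial)^k\xi_y(\gamma_j)\big)\frac{\partial}{\partial(\partial^k\gamma_j)}.$$
Then $\iota$ extends to an equivariant differential homomorphism $K\{u\}\to\widehat A_n(K')$. It is injective because the Jacobian is invertible. Lemmas \ref{base} and \ref{split} give $\V\hookrightarrow\V'\hot\W_n$, where $\V'$ has rank $m-d-n<m$. The differential transcendence degree has grown by $d-n$, as required.

\emph{Case (b).} Apply Lemma \ref{heis}.

\emph{Case (c).} All derivations of $\fs$ are inner, so $\fk=\fs\oplus\mathfrak c$, where $\mathfrak c\supset K$ is the centralizer of $\fs$. The form is nondegenerate on $\fq=\mathfrak c/K$. After choosing a $K$-linear section $\fq\to\mathfrak c$, we can write
$$[y_\lambda y']=[y,y']_\fq+(\nabla y,y')+\lambda(y,y')\qquad(y,y'\in\fq)$$
for a unique map $\nabla:\fq\to\fq$. By \eqref{courant}, $\nabla$ is a connection preserving the form. By the Jacobi identity, it is a derivation of the bracket.

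Extend $K$ by a Picard--Vessiot extension for $\nabla$ (cf.\ \cite[Chapter 1]{PS}), and then by a finite extension which splits $\fs$. This changes neither the constants nor the differential transcendence degree. Now $\fs=K\otimes\fs_0$ and $\fq=K\otimes\fq_0$, where $\fq_0=\ker\nabla$ is a complex Lie algebra with a nondegenerate level $\kappa_0$. The extended algebra is $K\otimes V^0(\fs_0)\otimes V^{\kappa_0}(\fq_0)$. Proposition \ref{nondeg}, applied to $\fq_0$, finishes the proof.
\end{proof}

\section{Quantum Hamiltonian reduction and its anomaly}

To compare the classical and quantum centres, we repeat the reduction in the family \eqref{family}. This time we only localize, and we keep track of the action of $\g$.

\subsection{Trace cocycles}
Let $K$ be a differential field and let $\V$ be a current algebra over $K[\hbar]$ whose brackets are divisible by $\hbar$. Write $[a_\lambda b]=\hbar\{a_\lambda b\}$. Suppose that each $x\in\g$ acts by a $\C[\hbar]$-linear conformal derivation $\{x_\lambda\,\cdot\,\}$.

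From now on the generators of $\V$ are denoted by $\hat y_a$, and their classes in the Poisson vertex algebra $\V/\hbar\V$ by $y_a$. We put $y_0=\hat y_0=1$ and $\fk=\bigoplus_{a\ge0}Ky_a$, and we extend the lift $y\mapsto\hat y$ to $\fk$ by $K$-linearity. The letter $x$ denotes an element of the disjoint union $\g\sqcup\fk$, with $\hat x=x$ for $x\in\g$. We write $x_\lambda$ for the operator induced by $\{\hat x_\lambda\,\cdot\,\}$ on $\V/\hbar\V$, and we assume that it preserves $K$ and $\fk$. The form on $\fk$ is denoted by $B$, and its kernel by $\fri$.

A \emph{module} is a finite-dimensional $K$-space $R$ with additive maps $\cL_x:R\to R[\lambda]$ such that:
\begin{itemize}
\item $\cL_x(fr)=(x_\lambda f)r+f\cL_xr$ for $f\in K$;
\item $y\mapsto\cL_y$ is a $K$-linear map $\fk/K\to\operatorname{End}_KR$;
\item $[\cL_x,\cL_y]=\cL_{x_\lambda y}$ for $y\in\fk$.
\end{itemize}
For example, $\fk/K$ is a module. Let $A_x$ be the matrix of $\cL_x$ in a basis of $R$, and set
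\begin{equation}\label{psi}
\psi_R(x,y)=\tr\big(((\lambda+\partial)A_x)\,A_y\big)\in K[\lambda]\qquad(y\in\fk).
\end{equation}
Expressions of this kind describe the anomaly of chiral differential operators \cite{GMS}. We write $\psi\sim\psi'$ if $\psi-\psi'$ has the form
$$(d\phi)(x,y)=x_\lambda\phi(y)-\phi(x_\lambda y)$$
for a $K$-linear map $\phi:\fk/K\to K$.

\begin{lemma}\label{trace}
Up to $\sim$, the function $\psi_R$ does not depend on the basis. It is additive in exact sequences, it is unchanged by passing to the dual module, and it vanishes if $\fk$ acts trivially.
\end{lemma}

\begin{proof}
A change of basis $g$ replaces $A_x$ by $g^{-1}(A_x+\eta)g$, where $\eta=(x_\lambda g)g^{-1}$. Put $\theta=(\partial g)g^{-1}$. Then $\psi_R(x,y)$ increases by
$$\tr\big(((\lambda+\partial)\eta-[\theta,\eta])A_y\big)-\tr\big(\theta[A_x,A_y]\big).$$
We have $(\lambda+\partial)\eta-[\theta,\eta]=x_\lambda\theta$ and $[A_x,A_y]=A_{x_\lambda y}-x_\lambda A_y$. So the increase is $d\phi$, with $\phi(y)=\tr(\theta A_y)$. The other assertions follow by using adapted and dual bases.
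\end{proof}

\begin{definition}
We call $\V$ a \emph{stage} if for all $x\in\g\sqcup\fk$ and $y\in\fk$
\begin{equation}\label{stage}
\{\hat x_\lambda\hat y\}=\widehat{x_\lambda y}-\tfrac\hbar2\,\psi_{\fk/K}(x,y).
\end{equation}
\end{definition}

By \eqref{family}, $V_\hbar$ is a stage with $K=\C$. Replacing $\hat y$ by $\hat y+\hbar\phi(y)$ adds $\hbar\,d\phi$ to the last term of \eqref{stage}. So it is enough to verify that term up to $\sim$. Also, in a stage we may use any basis of $\fk/K$ after adjusting the lift.

\subsection{Reduction along an abelian ideal}
Let $\V$ be a stage, and suppose that $\fri$ is in case (a) of Lemma \ref{trich}. Choose the basis so that $1$ and $u^p=y_p$, $1\le p\le d$, span $\fa$. All the matrices $A_x$ are then block triangular, and they are strictly so for $x\in\fa$. Hence $\psi_{\fk/K}(x,u^p)=0$. So the $\hat u^p$ commute, and $\{\hat x_\lambda\,\cdot\,\}$ acts on the differential $K$-algebra which they generate by the classical formulas. We identify this algebra with $A=K\{u\}$ and omit hats on it. Put $L=K\langle u\rangle$, and let $\V_L\supset\V$ be the change of base along $A[\hbar]\subset L[\hbar]$.

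\begin{proposition}\label{abelian}
The commutant $\V'$ of $\fa$ in $\V_L$ is a stage over $L$, of smaller rank than $\V$. For $c=0,1$, its specialization at $\hbar=c$ is the joint kernel of the $\{{u^p}_\lambda\,\cdot\,\}$ in the specialization of $\V_L$.
\end{proposition}

\begin{proof}
We sum over repeated indices, with $0\le a,b\le m$ and $1\le p,q\le d$. Let $L_0=K(u^1,\dots,u^d)\subset L$, and let $\partial_p=\partial/\partial u^p$ on $L_0$. Put $\xi_a^p=[y_a,u^p]\in\fa$ and
$$\fk_0'=\{f^ay_a\mid f^a\in L_0,\ f^a\xi_a^p=0\text{ for all }p\},\qquad\fk'=L\fk_0'.$$
By the Jacobi identity, every $x_\lambda$ preserves $\fk_0'$.

\emph{Step 1: the lift.} For $y=f^ay_a\in\fk_0'$ define
\begin{equation}\label{lift}
\tilde y=\hat y_af^a-\hbar\,(\partial_pf^a)\,\partial\xi_a^p.
\end{equation}
The presentation of $y$ is ambiguous only in the terms with $a\le d$, and for these $\xi_a^p=0$. So $\tilde y$ is well defined. By \eqref{W1} it commutes with $L$. For $g\in L_0$, the commutator formula gives
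$$g(\hat y_af^a)=\hat y_a(gf^a)-\hbar f^a\partial(\xi_a^p\,\partial_pg)=\hat y_a(gf^a)-\hbar(\partial_pg)f^a\,\partial\xi_a^p.$$
Hence $y\mapsto\tilde y$ is $L_0$-linear. We extend it $L$-linearly to $\fk'$.

\emph{Step 2: the bracket.} Let $x\in\g\sqcup\fk$. Write $x_\lambda y_a=C_a^by_b$ with $C_a^b\in K[\lambda]$, and put $\dot C=(\lambda+\partial)C$. Then $x_\lambda y=g^ay_a$, where $g^a=x_\lambda f^a+C_b^af^b$. For $C\in K$ and $f\in L_0$, formula \eqref{W2} gives
$$(C\hat y_b)f=\hat y_b(Cf)+\hbar(\partial C)\,\xi_b^p\,\partial_pf.$$
Together with \eqref{W1} and \eqref{stage}, this yields
\begin{equation}\label{first}
\{\hat x_\lambda\hat y_af^a\}=\hat y_ag^a-\tfrac\hbar2f^a\psi_{\fk/K}(x,y_a)+\hbar\,\dot C_a^b\,\xi_b^p\,\partial_pf^a.
\end{equation}
For the second term of \eqref{lift} we use the identities
\begin{equation}\label{jac}
x_\lambda(\partial_pf)=\partial_p(x_\lambda f)-C_q^p\,\partial_qf,\qquad x_\lambda\xi_a^p=C_a^b\xi_b^p+C_p^q\xi_a^q.
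\end{equation}
The first is checked on $K$ and on the $u^q$, and the second is the Jacobi identity. The two terms of the form $C_p^q(\partial_pf^a)\partial\xi_a^q$ cancel, and we obtain
\begin{equation}\label{second}
x_\lambda\big((\partial_pf^a)\,\partial\xi_a^p\big)=(\partial_pg^a)\,\partial\xi_a^p+\dot C_a^b\,\xi_b^p\,\partial_pf^a+\dot C_p^q\,\xi_a^q\,\partial_pf^a.
\end{equation}
Differentiating $f^a\xi_a^q=0$ gives
\begin{equation}\label{iso}
\xi_a^q\,\partial_pf^a=-f^a\,\partial_p\xi_a^q.
\end{equation}
Now $(\partial_p\xi_a^q)$ is the matrix of $y_a$ on $\fa/K$. So the last term of \eqref{second} is $-f^a\psi_{\fa/K}(x,y_a)$.

Set $R_1=L\otimes_K\fk/\fa$ and $R_2=L\otimes_K\fa/K$. Let $x$ act on them by the Leibniz rule, and let $y=f^ay_a\in\fk'$ act by the matrix $f^aA_{y_a}$. Since $\psi_{\fk/K}=\psi_{\fk/\fa}+\psi_{\fa/K}$, formulas \eqref{first} and \eqref{second} give
\begin{equation}\label{anomaly}
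\{\hat x_\lambda\tilde y\}=\widetilde{x_\lambda y}-\tfrac\hbar2\big(\psi_{R_1}(x,y)-\psi_{R_2}(x,y)\big).
\end{equation}
By \eqref{W1} this extends from $\fk_0'$ to all $y\in\fk'$.

Formula \eqref{anomaly} also holds for $x=h^by_b\in\fk'$, with $\tilde x$ in place of $\hat x$. Indeed, $\tilde x$ differs from $h^b\hat y_b$ by an element of $\hbar L$, which commutes with $\tilde y$. By \eqref{W3}, the bracket is then obtained from the cases $x=y_b$ by applying $h^b+(\partial h^b)\,d/d\lambda$. The same rule holds for $x_\lambda y$ and for \eqref{psi}.

\emph{Step 3: the cancellation.} The spaces $R_1$ and $R_2$ are modules for $\g\sqcup\fk'$. By \eqref{jac}, the pairing
$$R_1\times R_2\to L,\qquad(y_a,u^p)\mapsto\xi_a^p,$$
is invariant. Its left kernel is the module $\fk'/L$. By \eqref{iso}, $\fk'$ acts trivially on its right kernel $N$. Since $R_1/(\fk'/L)\cong(R_2/N)^*$, Lemma \ref{trace} gives
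$$\psi_{R_1}-\psi_{R_2}\sim\psi_{\fk'/L}.$$
So \eqref{anomaly} is the stage relation for $\fk'$, up to $\sim$.

\emph{Step 4: the commutant.} Let $n$ be the rank of the matrix $(\xi_a^p)$. Choose $\gamma_1,\dots,\gamma_n$ among the $u^p$, and $b_1,\dots,b_n\in\sum_aL_0\hat y_a$, so that $\{{b_i}_\lambda\gamma_j\}=\delta_{ij}$. By Lemma \ref{base}, the $b_i$ and the lifts of a basis of $\fk'/L$ freely generate $\V_L$ over $L[\hbar]$. In particular, these lifts generate a stage $\V'$ of rank $m-d-n$. The coefficients of $\{{\gamma_j}_\lambda\,\cdot\,\}$ act on ordered monomials as non-zero multiples of the derivatives $\partial/\partial b_{j(-k)}$. So their joint kernel is $\V'$, and the same holds after specializing $\hbar$.
\end{proof}

\subsection{Reduction along a Heisenberg ideal}

\begin{proposition}\label{heis2}
Let $\V$ be a stage, with $\fri$ in case (b) of Lemma \ref{trich}. Then the commutant $\V'$ of $\fn$ is a stage over $K$ of smaller rank, and $\V$ is the tensor product of $\V'$ with the Weyl algebra generated by a symplectic basis of $\fn/K$.
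\end{proposition}

\begin{proof}
Use a basis which begins with the elements $w_i$ of Lemma \ref{heis}. As before, $\psi_{\fk/K}(x,w_i)=0$. For a polynomial $H$ of degree at most two in the $w_i$, let $\widehat H$ be its lift, ordered as in \eqref{Hy}. The proof of Lemma \ref{heis} gives the tensor product decomposition, with $\V'$ generated by the lifts $\hat y-\widehat H_y$ of the elements $y'=y-H_y$.

Write $x_\lambda w_i=C_i^kw_k+C_i^0$. By \eqref{W1} and \eqref{W2},
$$\{\hat x_\lambda\widehat H_y\}=\widehat{x_\lambda H_y}+\tfrac\hbar2\,h^{ij}\,\dot C_i^k\,\omega_{kj}.$$
Since $[y,w_k]=h^{ij}\omega_{jk}w_i$, the last term is $-\frac\hbar2\psi_{\fn/K}(x,y)$. Subtracting this from \eqref{stage}, we find that $\{\hat x_\lambda(\hat y-\widehat H_y)\}$ is the lift of $x_\lambda y'$ minus $\frac\hbar2\psi_{\fk/\fn}(x,y)$. As $\fk/\fn\cong\fk'/K$, this is the stage relation for $\V'$.
\end{proof}

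\section{The centre}

Start with $V_\hbar$ and apply Propositions \ref{abelian} and \ref{heis2} as long as possible. The ranks decrease, so we reach a stage for which $\fri=K\oplus\fs$ is as in case (c). We call it \emph{terminal}.

For a stage $\V$ and $c\in\{0,1\}$, put $\V_c=\V/(\hbar-c)\V$. A vector $v\in\V_c$ is \emph{normal} if $\{\hat y_\lambda v\}\in K[\lambda]v$ for all $y\in\fk$. At the first stage, every semi-invariant is normal.

\begin{lemma}\label{normal}
In Propositions \ref{abelian} and \ref{heis2}, every normal vector of $\V_c$ lies in $\V'_c$ and is normal there.
\end{lemma}

\begin{proof}
Let $v$ be normal. For $u\in\fa$, the coefficients of $\{u_\lambda\,\cdot\,\}$ lower the number of factors outside $\fa$. They are therefore locally nilpotent, so they kill $v$. The same holds for the Weyl generators in the Heisenberg case. Hence $v\in\V'_c$. It is normal there by \eqref{W3}.
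\end{proof}

\subsection{The terminal stage}
We recall the Feigin--Frenkel theorem in the form we need, together with its classical counterpart.

\begin{theorem}[\cite{FF,RT}; see \cite{Fr}]\label{FFthm}
Let $\fs_0$ be a complex semisimple Lie algebra, and let $P_1,\dots,P_r$ be free homogeneous generators of $S(\fs_0)^{\fs_0}$. Then $\cP^0(\fs_0)^{\fs_0[t]}=\C\{P_1,\dots,P_r\}$. The centre of $V^{-\Kil/2}(\fs_0)$ is $\C\{S_1,\dots,S_r\}$, where $S_i$ has PBW symbol $P_i$.
\end{theorem}

\begin{proposition}\label{terminal}
A terminal stage $\V$ contains a central differential polynomial algebra $Z$ over $K$ which is preserved by $\g$ and has the following property. For $c=0,1$, the map $Z\to\V_c$ is injective, and its image is the set of normal vectors.
\end{proposition}

\begin{proof}
We have $\fk/K=\fs\oplus\fq$, where $\fq$ is the centralizer of $\fs$, and $B$ is nondegenerate on $\fq$.

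\emph{Step 1: the split case.} Assume that $\fs=K\otimes\fs_0$. Use a basis of $\fs_0$ followed by a basis of $\fq$, the latter taken in the centralizer of $\fs$ in $\fk$. For $y\in\fs$ we then have $\psi_{\fk/K}(x,y)=\psi_\fs(x,y)$. By \eqref{stage}, the lift of $\fs_0$ generates the Rees algebra of $V^{-\Kil/2}(\fs_0)$. Moreover $\V$ is its tensor product with a current algebra $\V(\fq)$. We regard the $S_i$ as elements of this Rees algebra and put $Z=K\{S_1,\dots,S_r\}$.

Let $x\in\g$. In the chosen basis, the coefficients of its matrix on $\fs$ are derivations. So this matrix is $\sum_k\lambda^k\ad z_k$ with $z_k\in\fs$. By \eqref{stage}, $\{x_\lambda\,\cdot\,\}$ agrees on the lift of $\fs_0$ with the bracket with $\sum_k(-\partial)^k\hat z_k$. The two therefore agree on the $S_i$, and $\{x_\lambda S_i\}=0$. Thus $\g$ preserves $Z$.

A normal vector is killed by the perfect Lie algebra $\fs_0[t]$. By Theorem \ref{FFthm}, it remains to show that a normal vector $v\ne0$ of $\V(\fq)_c$ lies in $K$.

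Filter $\V(\fq)_c$ by weight, giving $K$ weight $0$ and $y_{a(-k)}$ weight $k$. The associated graded space is the usual vacuum module of $\fq$ over the field $K$, at the level $B-\frac12\Kil_\fq$, if $c=1$. It is $\cP^B(\fq)$ if $c=0$. Let $\bar v$ be the leading term of $v$, of weight $N$. It is killed by all positive modes, and $y_{(0)}\bar v=\chi(y)\bar v$ for a character $\chi$ of $\fq$.

Let $c=0$ and suppose that $N>0$. Take the largest $k$ such that some $y_{a(-k)}$ occurs in $\bar v$. Then $y_{(k)}$ acts on $\bar v$ as $k\sum_aB(y,y_a)\,\partial/\partial y_{a(-k)}$. This contradicts the nondegeneracy of $B$.

Let $c=1$, and let $y^a$ be the basis dual to $y_a$ under $B$. The Sugawara operator
$$\tfrac12\sum_ay_{a(0)}y^a_{(0)}+\sum_a\sum_{k>0}y_{a(-k)}y^a_{(k)}$$
is the weight operator (cf.\ \cite{FS}). Hence $N=\frac12\chi(z)$, where $z$ is defined by $B(z,\cdot)=\chi$. But $z\in[\fq,\fq]^\perp$ is central in $\fq$. So $z_{(0)}=0$, which gives $\chi(z)=0$ and $N=0$.

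\emph{Step 2: descent.} In general, $\fs$ splits over a finite Galois extension $\widetilde K$ of $K$, with group $\Gamma$. The derivations $\partial$ and $x_\lambda$ extend uniquely to $\widetilde K$. So $\widetilde\V=\widetilde K\otimes_K\V$ is a terminal stage, on which $\Gamma$ commutes with $\g$.

An automorphism of $\widetilde K\otimes\fs_0$ acts on invariant polynomials through a diagram automorphism. Hence $\Gamma$ preserves the complex subalgebra $S(\fs_0)^{\fs_0}$ of $\widetilde\V_0$. Choose the $P_i$ so that they span a $\Gamma$-stable space $U$, and average the linear map $U\to\widetilde\V$, $P_i\mapsto S_i$, over $\Gamma$. The new elements $S_i$ are still central and killed by $\g$. They still have the class $P_i$ at $\hbar=0$ and the PBW symbol $P_i$ at $\hbar=1$. So $\widetilde Z=\widetilde K\{S_1,\dots,S_r\}$ has the required properties, and it is now $\Gamma$-stable. Take $Z=\widetilde Z^\Gamma$. By Galois descent it is freely generated by a $K$-basis of $(\widetilde K\otimes U)^\Gamma$.
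\end{proof}

\subsection{Clearing denominators}
The fields of all the stages are contained in $Z$. Let $M$ be the differential subfield of $\Frac Z$ on which $x_\lambda=0$ for all $x\in\g$.

\begin{lemma}\label{denom}
For each $f\in M$ there is $0\ne a\in Z$ such that $af\in Z$, and such that $a$ and $af$ are semi-invariants of $V_\hbar$ of equal weight.
\end{lemma}

\begin{proof}
In any stage, $\g$ does not raise the PBW degree, and the associated graded algebra is a domain. We prove, by descending induction along the stages $\V$, that there is $a\ne0$ with
\begin{equation}\label{claim}
a,\,af\in Z\cap\V,\qquad\{x_\lambda a\}\in K[\lambda]a\quad(x\in\g).
\end{equation}
At the terminal stage, let $a$ be the denominator of $f$ in lowest terms. Since $f$ is invariant, $a$ divides the coefficients of $x_\lambda a$. The quotients lie in $K$ by degree. In a Heisenberg step there is nothing to prove, because $\V'\subset\V$ and the field is unchanged.

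Consider an abelian step, and let $a$ satisfy \eqref{claim} for $\V'$. Make $\V_L$ a module over $A=K\{u\}$ by letting $\partial^ku^p$ act as $k!\,u^p_{(-1-k)}$. Non-zero elements of $A$ act bijectively on $\gr\V_L$, so $\V_L$ is a vector space over $L$. By \eqref{W2}, on $\V'$ this is the usual multiplication by $L$. By the PBW theorem, $\V$ is a free $A$-module which spans $\V_L$. Since $A$ is factorial, it follows that
$$I=\{b\in L\mid ba\in\V,\ baf\in\V\}$$
is a non-zero principal fractional ideal. After multiplying $a$ by a generator, we may assume that $I=A$.

We still have $\{x_\lambda a\}=\ell a$ with $\ell\in L[\lambda]$, and so $\{x_\lambda af\}=\ell af$. Since $\g$ preserves $\V$, the coefficients of $\ell$ lie in $I=A$. By degree they lie in $K$. This proves \eqref{claim} for $\V$.

At the first stage we get $\ell\in\C[\lambda]$. It is constant, because positive modes lower the conformal weight.
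\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $c\in\{0,1\}$. By Lemma \ref{normal} and Proposition \ref{terminal}, the semi-invariants of $V_\hbar/(\hbar-c)$ lie in a copy of the differential domain $Z$. The ratios of those of equal weight lie in $M$. By Lemma \ref{denom}, they exhaust $M$. For $c=1$ this proves (1) and identifies $\cZ^\kappa(\g)$ with $M$.

For $c=0$, write a rational invariant of the polynomial algebra $\cP^B(\g)$ in lowest terms. Its numerator and denominator divide their images under $\g[t]$. By conformal weight, they are semi-invariants, and their weights are equal. So $(\Frac\cP^B(\g))^{\g[t]}$ is also identified with $M$. This proves (2), and (3) is Lemma \ref{denom} with $a'=af$.
\end{proof}

\subsection{Examples}

\begin{example}
For $\fh_4$, the only non-zero value of the Killing form is $\Kil(J,J)=2$. A general form $B$ is given by $B(E,F)=B(I,J)=k$ and $B(J,J)=l$. If $k\ne0$, the first stage is terminal and $\cZ^\kappa=\C$. If $k=0$, we first invert $\C\{I\}\setminus\{0\}$ and then split off $E$ and $F/I$. The result is $\cZ^\kappa=\C\langle I\rangle$ for $l\ne0$, and $\cZ^\kappa=\C\langle I,\,EF+IJ\rangle$ for $l=0$.
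\end{example}

\begin{example}\label{ex-sl2}
Let $\g=\mathfrak{sl}_2\ltimes\C^2$, where $\C^2$ has a basis $p,q$ with $[e,q]=p$ and $[f,p]=q$. Let $\kappa(e,f)=k$, so that $B(e,f)=k+\frac52$. Reduction along the span of $1,p,q$ leaves the single generator $pq\,h+q^2e-p^2f$. It is isotropic, so a second abelian step reaches the terminal stage. For every $k$, the field $\cZ^\kappa(\g)$ is generated by the central vector
$$h(pq)+e(qq)-f(pp)-(k+4)(q\,\partial p-p\,\partial q)$$
and its derivatives. The corresponding gauge invariant is the same expression with $k+\frac52$ in place of $k+4$.
\end{example}

\section{Conclusion and future work}

We have realized every affine vertex algebra in terms of a reductive one and free fields. We have also shown that, birationally, its centre is the classical one at the level shifted by half the Killing form. The following questions are not settled here.

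\begin{enumerate}
\item Theorem \ref{thmA} allows power series in the $\gamma_j$. For algebraic $\g$ one may ask whether Weyl algebras and copies of $\Pi$ suffice, as they do in \cite{AB}.
\item Theorem \ref{thmB} compares fields. It does not assert that the classical and quantum centres are isomorphic as rings. A description of the ring requires control of the denominators in Lemma \ref{denom}.
\item The problem in \cite{AB} also mentions Lie superalgebras. Our induction does not cover them, because the generators of an odd abelian ideal cannot be inverted.
\end{enumerate}

\end{document}
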